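\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Sobolev--Escobar bridge equation]{Classification of positive solutions of the Sobolev--Escobar bridge equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Euler--Lagrange equation of the Sobolev--Escobar bridge inequality,
\[
-\Delta_pu=\lambda u^{\frac{np}{n-p}-1}\ \text{ in }\R^n_+,\qquad
|\nabla u|^{p-2}\partial_\nu u=\sigma u^{\frac{(n-1)p}{n-p}-1}\ \text{ on }\partial\R^n_+,
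\]
for all \(1<p<n\) and coefficients \(\lambda,\sigma\) of either sign. An explicit curve divides the \((\lambda,\sigma)\)-plane in two. On one side, every positive solution is a multiple of a bridge minimizer. On the other side there is no positive solution. Nothing is assumed about energy, boundedness or decay. Off this curve, the theorems of Li--Zhu and Chipot--Shafrir--Fila thus extend from \(p=2\) to every \(p\). We also prove a Harnack inequality of Schoen type for local solutions.

\medskip
\noindent\textbf{Key words:} Liouville theorem, \(p\)-Laplacian, Sobolev inequality, Trace inequality.
\end{abstract}

\maketitle

\section{Introduction}

The extremals of a sharp Sobolev inequality solve an elliptic equation with critical growth. Once they are known, one asks whether the equation has any other positive solution. For blow-up analysis this question has to be answered with no condition at infinity, because a limit of rescaled solutions comes with no bound on its energy.

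We consider the question on the half-space
\[
\HH:=\{x=(x_1,x')\in\R\times\R^{n-1}:x_1>0\},\qquad n\ge2.
\]
Throughout, \(1<p<n\) and
\[
p'=\frac p{p-1},\qquad p^*=\frac{np}{n-p},\qquad p^\#=\frac{(n-1)p}{n-p},\qquad a=\frac{n-p}p .
\]
The sharp Sobolev inequality of Aubin and Talenti \cite{Aubin,Talenti} and the sharp trace inequality of Escobar and Nazaret \cite{Escobar88,Nazaret} are both contained in the bridge problem
\begin{equation}\label{eq:bridge}
\Phi(T)=\inf\bigl\{\|\nabla u\|_{L^p(\HH)}:\ \|u\|_{L^{p^*}(\HH)}=1,\ \|u\|_{L^{p^\#}(\partial\HH)}=T\bigr\}.
\end{equation}
Its minimizers for \(T>0\) were found by Carlen--Loss \cite{CL} when \(p=2\) and by Maggi--Neumayer \cite{MN} in general. Up to symmetries and normalization, they are the functions
\begin{equation}\label{eq:minimizers}
\bigl(|x-se_1|^{p'}+\vartheta\bigr)^{-a},\qquad \vartheta\in\{1,0,-1\},
\end{equation}
with \(s\) such that the bracket is positive on \(\overline\HH\). The three values of \(\vartheta\) correspond to \(T\) below, at and above the Escobar threshold \(T_E\). Fan--Li--Zhang \cite{FLZ} proved local quadratic stability of the minimizers for \(p=2\), and Neumayer \cite{Neumayer} proved qualitative stability for all \(p\). For quantitative results at \(T=T_E\) with general \(p\), see \cite{MZZ,YZ}.

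Our subject is the Euler--Lagrange equation of \eqref{eq:bridge},
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
-\Delta_pu&=\lambda\,u^{p^*-1}&&\text{in }\HH,\\
|\nabla u|^{p-2}\partial_\nu u&=\sigma\,u^{p^\#-1}&&\text{on }\partial\HH,
\end{aligned}
\right.
\end{equation}
where \(\nu=-e_1\). Both multipliers change sign along the bridge: \(\sigma<0\) for small \(T\), and \(\lambda<0\) for \(T>T_E\). By a positive solution we mean a weak solution \(u\in C^1(\overline\HH)\) with \(u>0\) on \(\overline\HH\). Every nonzero, nonnegative, locally bounded weak solution is of this kind; see Subsection~\ref{subsec:change}.

For \(p=2\), Escobar \cite{Escobar90} classified the solutions that are regular at infinity. Li--Zhu \cite{LiZhu} and Chipot--Shafrir--Fila \cite{CSF} removed this assumption by moving spheres and planes, and Li--Zhang \cite{LiZhang} obtained boundary versions of Schoen's Harnack inequality. These proofs use the Kelvin transform, which is not available when \(p\ne2\). For general \(p\), solutions of finite energy were classified on \(\R^n\) in \cite{DMMS,Vetois,Sciunzi}, for \(\sigma=0\) in \cite{CFR}, and for \(\lambda=0\) in \cite{Zhou}. On \(\R^n\), the energy assumption was removed in \cite{CMR,Ou} for certain ranges of \(n\) and \(p\). We know of no classification without such an assumption when \(p\neq2\) and both nonlinearities are present.

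Besides the loss of conformal invariance, there are two obstacles. If \(\lambda\) or \(\sigma\) is negative, then \(u\) is not a supersolution of the homogeneous Neumann problem. Moreover, the natural auxiliary function \(P\) of \eqref{eq:w} obeys a maximum principle in the interior, but its conormal derivative has no evident sign when \(\sigma\ne0\).

Our proof has two steps, and neither uses a maximum principle for \(P\). We first show that every solution is close to one of the explicit solutions at some place and some scale. Otherwise a covering argument supplies the coercive term that the integral method of Gidas--Spruck \cite{GS} and Serrin--Zou \cite{SZ} loses at the critical exponent, and that method gives a contradiction; see Proposition~\ref{prop:reduction}. We then show that the explicit solutions are isolated; see Proposition~\ref{prop:rigidity}. A comparison argument (Appendix~\ref{sec:appendix}) bounds the error from one side, the Pohozaev identity restricts its growth, and an identity of Obata type \cite{Obata} forces it to vanish. Playing positivity against the Pohozaev identity is an idea from Schoen's blow-up analysis of the Yamabe equation.

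To state the results, put
\[
K:=\frac{p'\lambda}{n\,a^{p-1}},\qquad h:=\frac{\sigma}{a^{p-1}},\qquad
\Theta:=K+\max\{h,0\}^{p'} .
\]
When \(\Theta>0\), equation \eqref{eq:main} has the family of positive solutions
\[
\mathcal M:=\left\{\left(\frac{p'\kappa}{|\kappa(x-z)+he_1|^{p'}+K}\right)^{a}:\ \kappa>0,\ z\in\partial\HH\right\}.
\]
Up to symmetries and a constant factor, these are the minimizers \eqref{eq:minimizers}.

\begin{theorem}\label{thm:main}
Let \(1<p<n\) and \(\lambda,\sigma\in\R\).
\begin{enumerate}
\item[(i)] If \(\Theta>0\), every positive solution of \eqref{eq:main} belongs to \(\mathcal M\).
\item[(ii)] If \(\Theta<0\), then \eqref{eq:main} has no positive solution.
\end{enumerate}
\end{theorem}

The method also gives a universal estimate for local solutions. Write \(B_R^+=B_R\cap\overline\HH\).

\begin{theorem}\label{thm:harnack}
Let \(1<p<n\) and \(\Theta>0\). There is \(C=C(n,p,\lambda,\sigma)\) such that every positive \(u\in C^1(B_{3R}^+)\) solving \eqref{eq:main} in \(B_{3R}^+\) satisfies
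\[
\Bigl(\sup_{B_R^+}u\Bigr)\Bigl(\inf_{B_{2R}^+}u\Bigr)^{p-1}\le C\,R^{p-n}.
\]
\end{theorem}

\begin{remark}
The condition \(\Theta>0\) covers the whole bridge \(0<T<\infty\). On the curve \(\Theta=0\) there are solutions that depend only on \(x_1\). For \(c>0\) they are \((c+h^{1/(p-1)}x_1)^{-a}\) if \(h\ge0\), and \(c+(|\sigma|c^{p^\#-1})^{1/(p-1)}x_1\) if \(h<0\). We do not classify the solutions on this curve.

Our proof includes the cases \(\lambda\sigma=0\) and the equation on \(\R^n\). These problems with a single nonlinearity are under intense study, and we claim no priority for them.
\end{remark}

\section{Reduction to solutions near a bubble}

\subsection{Change of unknown and regularity}\label{subsec:change}

For \(t\in[0,\infty]\) let \(\HH_t=\{x_1>-t\}\), so that \(\HH_\infty=\R^n\). Set
\[
w=u^{-1/a},\qquad V=V[w]=|\nabla w|^{p-2}\nabla w .
\]
Since \(|\nabla u|^{p-2}\nabla u=-a^{p-1}w^{-n/p'}V\), equation \eqref{eq:main} on \(\HH_t\) becomes
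\begin{equation}\label{eq:w}
\dv V=P:=\frac n{p'}\,\frac{|V|^{p'}+K}{w}\quad\text{in }\HH_t,
\qquad V_1=h\quad\text{on }\partial\HH_t .
\end{equation}
From now on a \emph{solution} is a positive \(C^1\) solution of \eqref{eq:w} on a relatively open subset of \(\overline{\HH_t}\). It is \emph{entire} if it is defined on all of \(\overline{\HH_t}\). A \emph{rescaling} of \(w\) is a function \(w(y+\ell x)/\ell\) with \(\ell>0\); it is again a solution. A \emph{bubble} is an entire solution of the form
\begin{equation}\label{eq:bubble}
W_{\kappa,\xi}(x)=\frac{|\kappa x+\xi|^{p'}+K}{p'\kappa},\qquad\kappa>0,\quad\xi\in\R^n.
\end{equation}
For this function \(V=\kappa x+\xi\) and \(P=n\kappa\). On \(\HH\) the boundary condition reads \(\xi_1=h\), so the bubbles there correspond to \(\mathcal M\). Positivity of a bubble requires \(\Theta>0\) if \(t<\infty\), and \(K>0\) if \(t=\infty\).

We use three known facts.
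\begin{enumerate}
\item[(R1)] Bounded nonnegative weak solutions of \eqref{eq:main} are locally \(C^{1,\alpha}\) up to the flat boundary. The local estimates depend only on \(n,p,\lambda,\sigma\) and the bound \cite{DiBenedetto,Lieberman}.
\item[(R2)] A nonzero nonnegative \(C^1\) solution of \eqref{eq:main} on \(\HH_t\) is positive in \(\HH_t\), and \(\partial_1u>0\) at any boundary zero \cite{Vazquez}. The boundary condition therefore excludes boundary zeros.
\item[(R3)] If \(\Delta_pv\in L^2_{\rm loc}\) in an open set, then \(|\nabla v|^{p-2}\nabla v\in W^{1,2}_{\rm loc}\) there \cite{CM}.
\end{enumerate}
By uniformly elliptic theory, a solution is smooth near every point where \(\nabla w\neq0\). If \(h\ne0\), this includes all boundary points. If \(h=0\), the even extension of \(w\) solves the interior equation across the boundary. In both cases (R3) shows that \(V\in W^{1,2}_{\rm loc}\) up to the boundary.

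The next lemma is the usual doubling argument; compare \cite{PQS}. Convergence on half-spaces \(\HH_{t_k}\) with \(t_k\to t<\infty\) is understood after the small translations that make the boundaries coincide.

\begin{lemma}\label{lem:select}
Let \(\Omega\) be \(\HH\) or \(\R^n\), let \(x_k\in\overline\Omega\), and let \(L_k\to\infty\). Let \(w_k\) be solutions on \(\overline\Omega\cap B(x_k,3L_kw_k(x_k))\). There are points \(y_k\in\overline\Omega\) such that
\[
\ell_k:=w_k(y_k)\le w_k(x_k),\qquad B(y_k,L_k\ell_k)\subset B(x_k,2L_kw_k(x_k)),
\]
and a subsequence of \(w_k(y_k+\ell_kx)/\ell_k\) converges in \(C^1_{\rm loc}\) to an entire solution on some \(\HH_t\). If \(\Omega=\HH\), then \(t=\lim (y_k)_1/\ell_k\).
\end{lemma}

\begin{proof}
Start from \(y=x_k\). If \(B(y,L_kw_k(y))\) contains a point where \(w_k<w_k(y)/2\), move to that point and repeat. The radii decrease at least by half at each step, so all the balls lie in \(B(x_k,2L_kw_k(x_k))\). The process stops, because \(w_k\) has a positive lower bound there. Let \(y_k\) be the last point. The rescaled functions equal \(1\) at the origin and are at least \(1/2\) on \(B_{L_k}\). Now apply (R1) and (R2).
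\end{proof}

\begin{lemma}\label{lem:flat}
Let \(K=0\) and \(h>0\). If \(y\in\HH\) and \(w\) is a solution on \(\overline\HH\cap B(y,\frac32y_1)\), then \(y_1\le C(n,p,h)\,w(y)\).
\end{lemma}

\begin{proof}
By rescaling we may take \(y=e_1\). The function \(u=w^{-a}\) is \(p\)-harmonic, and its even extension is \(p\)-superharmonic in \(B_{1/2}\). The Harnack and weak Harnack inequalities \cite{Trudinger} give \(u\ge c\,u(e_1)\) on \(B_{1/8}^+\). Test \eqref{eq:main} with \(\eta^pu^{1-p}\), where \(\eta\) is a cutoff function in \(B_{1/8}\). By Young's inequality,
\[
\sigma\int_{\partial\HH}\eta^pu^{p^\#-p}\le\int_\HH|\nabla\eta|^p .
\]
Since \(p^\#>p\), this bounds \(u(e_1)\).
\end{proof}

\subsection{Integral identities}

The identities of this subsection are versions of those in \cite{Obata,GS,Escobar90,SZ,CFR,Ou}. We prove them in the form we need. Write \((DV)_{ij}=\partial_jV_i\) and
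\[
E:=DV-\frac Pn\,I,\qquad G:=1+|\nabla w|^p,\qquad
A(q):=|q|^{p-2}\Bigl(I+(p-2)\frac{q\otimes q}{|q|^2}\Bigr).
\]
Then \(\tr E=0\). Since \(\nabla w=|V|^{p'-2}V\), the chain rule gives \(P\in W^{1,2}_{\rm loc}\) and
\begin{equation}\label{eq:gradP}
\nabla P=\frac nw\,E^{\mathsf T}\nabla w .
\end{equation}
Where \(\nabla w\ne0\) we have \(DV=A\,D^2w\) with \(A=A(\nabla w)\), so \(E=A^{1/2}SA^{-1/2}\) for a symmetric matrix \(S\). The condition number of \(A\) depends only on \(p\). Almost everywhere on \(\{V=0\}\) we have \(DV=0\), and hence \(E=0\). Therefore
\begin{equation}\label{eq:trace}
\tr(E^2)\ge c_p|E|^2\qquad\text{a.e.}
\end{equation}

\begin{lemma}\label{lem:identities}
Let \(w\) be a solution, and let \(\eta\) be a Lipschitz function with compact support in its domain. The support may meet \(\partial\HH_t\). Let \(X=V-\kappa x-\xi\), where \(\kappa\in\R\) and \(\xi\in\R^n\) are such that \(\eta X_1=0\) on \(\partial\HH_t\). Then
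\begin{align}
\int\eta^2w^{1-n}|E|^2&\le C\int w^{1-n}|X|^2|\nabla\eta|^2,\label{eq:obata}\\
\int\eta^2w^{-n-1}G^2&\le C\int\eta^2w^{-n-1}+C\int w^{1-n}G^{2/p'}|\nabla\eta|^2,\label{eq:second}
\end{align}
where \(C=C(n,p,K,h)\).
\end{lemma}

\begin{proof}
If \(Y,Z\) are \(W^{1,2}_{\rm loc}\) vector fields on \(\R^n\) and \(Z\) has compact support, then \(\int\tr(DY\,DZ)=\int\dv Y\dv Z\). By reflection, the same holds on a half-space for fields tangent to its boundary. Take \(Y=V-he_1\) and use \eqref{eq:gradP}:
\[
\int\tr(E\,DZ)=\frac{n-1}n\int P\dv Z=-(n-1)\int w^{-1}\nabla w\cdot EZ .
\]
Choose \(Z=\eta^2w^{1-n}X\). The terms containing \(\nabla w\) cancel, and \(\tr(E\,DX)=\tr(E^2)\). Thus
\[
\int\eta^2w^{1-n}\tr(E^2)=-2\int\eta\,w^{1-n}\,\nabla\eta\cdot EX .
\]
With \eqref{eq:trace} and the Cauchy--Schwarz inequality this gives \eqref{eq:obata}.

For \eqref{eq:second}, take \(X=V-he_1\). By \eqref{eq:w} and \eqref{eq:gradP},
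\[
\dv(w^{1-n}PX)=w^{-n}P\Bigl(-a|\nabla w|^p+\frac n{p'}K+(n-1)h\,\partial_1w\Bigr)+nw^{-n}\nabla w\cdot EX .
\]
Since \(a>0\), the first term on the right is at most \(w^{-n-1}(C-cG^2)\). Also \(|X|\le CG^{1/p'}\) and \(|P|\le CG/w\). Multiplying by \(\eta^2\) and integrating, we obtain
\[
c\int\eta^2w^{-n-1}G^2\le C\int\eta^2w^{-n-1}+C\int|\eta|\,w^{-n}G\bigl(|\eta||E|+G^{1/p'}|\nabla\eta|\bigr).
\]
Young's inequality and \eqref{eq:obata} now give \eqref{eq:second}.
\end{proof}

We shall also need the Pohozaev identity. For \(b\in\R\), define
\begin{equation}\label{eq:Pi}
\Pi_b[w]:=w^{-n}\Bigl\{(x\cdot\nabla w-w)(V-be_1)-\Bigl(\frac{|\nabla w|^p}p-\frac K{p'}-b\,\partial_1w\Bigr)x\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:pohozaev}
If \(w\) is a solution, then \(\dv\Pi_b[w]=0\) in distributions. If \(t=0\), then \(\Pi_h[w]\) is tangent to \(\partial\HH\).
\end{lemma}

\begin{proof}
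Both \(\nabla w\otimes V\) and \(|\nabla w|^p\) are \(C^1\) functions of \(V\), being homogeneous of degree \(p'>1\). Hence \(\Pi_0[w]\in W^{1,2}_{\rm loc}\), and the chain rule gives
\[
\dv\Pi_0[w]=w^{-n}(x\cdot\nabla w-w)(\dv V-P)=0\qquad\text{a.e.}
\]
With \(\varphi=w^{1-n}/(1-n)\) we have
\[
\Pi_0[w]-\Pi_b[w]=b\bigl\{(x\cdot\nabla\varphi+(n-1)\varphi)e_1-(\partial_1\varphi)\,x\bigr\},
\]
which is divergence free for every \(\varphi\). The last assertion is immediate from \(V_1=h\).
\end{proof}

\subsection{Existence of a bubble among the limits of rescalings}

\begin{proposition}\label{prop:reduction}
Let \(w\) be an entire solution on \(\Omega\), where either \(\Omega=\HH\) and \(\Theta\ne0\), or \(\Omega=\R^n\) and \(K\ne0\). Then a sequence of rescalings of \(w\) converges in \(C^1_{\rm loc}\) to a bubble. In particular, \(\Theta>0\).
\end{proposition}

\begin{proof}
For \(L\ge1\) and \(x\in\overline\Omega\), set
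\[
N_L(x):=\{y\in\Omega:\ |y-x|<Lw(x),\ w(y)<Lw(x)\}.
\]
The measure \(w^{2-n}|E|^2dx\) is invariant under rescaling. We claim that
\begin{equation}\label{eq:claim}
\inf_{x\in\overline\Omega}\int_{N_L(x)}w^{2-n}|E|^2=0\qquad\text{for every }L\ge1.
\end{equation}

Suppose that the infimum is positive for some \(L\). Constants may now depend on \(w\) and \(L\), but not on \(R\ge1\). Put
\[
\zeta=(1-|x|/R)_+,\qquad\eta=\zeta^n,\qquad \tau=\frac w{R\zeta}\ \text{ on }\Omega\cap B_R .
\]
If \(\tau(x)>1/(2L)\), then at \(x\) we have \(\eta^2w^{-n-1}=R^{-n-1}\zeta^{n-1}\tau^{-n-1}\le CR^{-n-1}\). If \(\tau(x)\le1/(2L)\), then \(\zeta\ge\zeta(x)/2\) on \(N_L(x)\), and so
\[
\eta(x)^2\le C\int_{N_L(x)}\eta^2w^{2-n}|E|^2\,dy .
\]
For \(y\in N_L(x)\) we have \(2Lw(x)\ge|x-y|+w(y)\). Hence, for each \(y\),
\[
\int_{\{x:\,y\in N_L(x)\}}w(x)^{-n-1}dx\le C\int_{\R^n}\frac{dx}{(|x-y|+w(y))^{n+1}}=\frac C{w(y)} .
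\]
Fubini's theorem now gives
\begin{equation}\label{eq:cover}
\int\eta^2w^{-n-1}\le C\int\eta^2w^{1-n}|E|^2+\frac CR .
\end{equation}
Combine \eqref{eq:second}, \eqref{eq:cover} and \eqref{eq:obata} with \(X=V-he_1\). Since \(w|\nabla\eta|=n\eta\tau\), we find
\[
I_R:=\int\eta^2w^{-n-1}G^2\le C\int_{\Omega\cap B_R}\eta^2w^{-n-1}G^{2/p'}\tau^2+\frac CR .
\]
Because \(G\ge1\), Young's inequality gives \(G^{2/p'}\tau^2\le\eps G^2+C_\eps\tau^{2p}\mathbf 1_{\{\tau^2>\eps\}}\). For a fixed small \(\eps\) it follows that
\[
I_R\le CR^{-n-1}\int_{\Omega\cap B_R\cap\{\tau^2>\eps\}}\zeta^{n-1}\tau^{2p-n-1}+\frac CR .
\]
If \(2p\le n+1\), the integrand is bounded. If \(2p>n+1\), it equals \(\zeta^{2n-2p}(w/R)^{2p-n-1}\), which is at most \(CR^{(2p-n-1)/(p-1)}\) by Lemma~\ref{lem:growth}. In both cases
\[
I_R\le CR^{-1}+CR^{-\frac{n-p}{p-1}} .
\]
This is impossible, since \(I_R\) is positive and nondecreasing in \(R\). So \eqref{eq:claim} holds.

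Choose \(x_k\) for which the integral over \(N_{2k}(x_k)\) is less than \(1/k\), and apply Lemma~\ref{lem:select} with \(L_k=k\). The resulting rescalings \(\tilde w_k\) converge to an entire solution \(w_\infty\) on some \(\HH_t\). Any fixed bounded set in the rescaled variables corresponds, for large \(k\), to a subset of \(N_{2k}(x_k)\). Hence the tensors \(E\) of \(\tilde w_k\) tend to zero in \(L^2_{\rm loc}\). By \eqref{eq:gradP}, the function \(P\) of \(w_\infty\) is a constant \(n\kappa\), and \(V[w_\infty]=\kappa x+\xi\).

If \(\kappa\ne0\), then \eqref{eq:w} shows that \(w_\infty\) is given by the formula in \eqref{eq:bubble}. Positivity at infinity forces \(\kappa>0\), so \(w_\infty\) is a bubble.

Suppose that \(\kappa=0\). Then \(K=-|\xi|^{p'}\), and \(w_\infty\) is affine and positive on \(\HH_t\). If \(t<\infty\), this means \(\xi=he_1\) with \(h\ge0\), so that \(\Theta=0\), which is excluded. If \(t=\infty\), it means \(\xi=0\) and \(K=0\). Our hypotheses then give \(\Omega=\HH\) and \(h>0\), and Lemma~\ref{lem:flat} yields \(t<\infty\), a contradiction.
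\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:harnack}}\label{sec:proof}

Consider solutions \(w_k\) on subsets of \(\overline{\HH_{t_k}}\) that converge in \(C^1_{\rm loc}\) to a bubble \(W\). After bounded translations and a fixed dilation,
\[
W(x)=\frac{|x+be_1|^{p'}+K}{p'},
\]
and we are in one of two cases:
\begin{equation}\label{eq:cases}
t_k=0,\quad b=h,\quad\Omega=\HH;\qquad\text{or}\qquad t_k\to\infty,\quad b=0,\quad\Omega=\R^n .
\end{equation}
The second case allows \(t_k=\infty\). Write \(\Omega_r=\Omega\cap B_r\) and \(S_r=\overline\Omega\cap\partial B_r\). Let \(V_k,P_k,E_k\) be the quantities attached to \(w_k\), and put
\[
W_s(x):=e^{-s}W(e^sx),\qquad Q:=\partial_sW_s|_{s=0}=x\cdot\nabla W-W,\qquad A:=A(\nabla W).
\]
Fix \(r_0\ge2\) so large that Lemma~\ref{lem:comparison} applies and that, for \(|x|\ge r_0\),
\begin{equation}\label{eq:far}
W\asymp|x|^{p'},\qquad Q\asymp|x|^{p'},\qquad \nabla W\neq0,\qquad A\asymp|x|^{2-p'}I .
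\end{equation}
Since \(A\,D^2W=I\), we also have \(A\nabla Q=x\).

\begin{lemma}\label{lem:nearest}
After rescalings that tend to the identity and preserve \eqref{eq:cases}, we have for large \(k\)
\begin{equation}\label{eq:nearest}
d_k:=\|w_k-W\|_{L^2(\Omega_{4r_0})}\le C\|E_k\|_{L^2(\Omega_{6r_0})}.
\end{equation}
\end{lemma}

\begin{proof}
All norms in this proof are in \(L^2(\Omega_{5r_0})\). Let \(n\kappa_k\) be the mean of \(P_k\) on this set. By \eqref{eq:gradP} and Poincar\'e's inequality, \(\|P_k-n\kappa_k\|\le C\|E_k\|\). Hence \(\|DV_k-\kappa_kI\|\le C\|E_k\|\), and there is \(\xi_k\in\R^n\) with
\[
\|V_k-\kappa_kx-\xi_k\|\le C\|E_k\|.
\]
The components of \(\xi_k\) are the means of those of \(V_k-\kappa_kx\), with one exception. If \(\Omega=\HH\), we take \((\xi_k)_1=h\), which is possible because \((V_k)_1-\kappa_kx_1-h\) vanishes on \(\partial\HH\). Thus \(\kappa_k\to1\) and \(\xi_k\to be_1\).

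Since \(w_k=\frac n{p'}(|V_k|^{p'}+K)/P_k\) and \(P_k\to n\) uniformly, we get \(\|w_k-W_{\kappa_k,\xi_k}\|\le C\|E_k\|\). It remains to apply the rescaling that takes \(W_{\kappa_k,\xi_k}\) to \(W\).
\end{proof}

\begin{lemma}\label{lem:linear}
Let \(\psi\ge0\) be of class \(C^1\) on \(\overline\Omega\setminus\overline{B_{2r_0}}\). Suppose that
\[
Y:=W^{-n}(Q\,A\nabla\psi-\psi\,x)
\]
is divergence free, is tangent to \(\partial\Omega\), and has zero flux through every \(S_r\) with \(r>2r_0\). Then
\[
\int_{\Omega_{2R}\setminus\Omega_R}|A\nabla\psi|^2\le CR^{n+2}\qquad\text{for all }R\ge8r_0,
\]
with \(C\) independent of \(R\).
\end{lemma}

\begin{proof}
Let \(\chi=\psi/Q\ge0\) and \(M=W^{-n}Q^2A\). Then \(Y=M\nabla\chi\). By \eqref{eq:far}, \(M\) is comparable to a power of \(|x|\) times the identity. Harnack's inequality, used after even reflection if \(\Omega=\HH\), gives \(\max_{S_r}\chi\le C\min_{S_r}\chi\) uniformly for \(r\ge4r_0\).

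Put \(m=\max_{S_{4r_0}}\chi\). If \(\chi\) were unbounded outside \(B_{4r_0}\), then \(\chi>m+1\) on some \(S_r\) with \(r>4r_0\). The function \(\phi=\min\{(\chi-m)_+,1\}\) would vanish on \(S_{4r_0}\) and equal \(1\) on \(S_r\), so that
\[
0<\int_{\Omega_r\setminus\Omega_{4r_0}}M\nabla\phi\cdot\nabla\phi
=\int_{\Omega_r\setminus\Omega_{4r_0}}Y\cdot\nabla\phi=\int_{S_r}Y\cdot\frac xr=0 .
\]
Hence \(\chi\) is bounded there, and Caccioppoli's inequality gives \(\int_{\Omega_{2R}\setminus\Omega_R}|\nabla\chi|^2\le CR^{n-2}\). The lemma follows from \(A\nabla\psi=\chi x+QA\nabla\chi\) and \(|QA|\le C|x|^2\).
\end{proof}

\begin{proposition}\label{prop:rigidity}
Let \(w_k\) be solutions converging in \(C^1_{\rm loc}\) to a bubble.
\begin{enumerate}
\item[(a)] If the \(w_k\) are entire, then \(w_k\) is a bubble for all large \(k\).
\item[(b)] If \(w_k\) is defined on \(\overline{\HH_{t_k}}\cap\overline{B_{R_k}}\) with \(R_k\to\infty\), then its maximum on \(\overline{\HH_{t_k}}\cap\partial B_{R_k}\) is not \(o(R_k^{p'})\).
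\end{enumerate}
\end{proposition}

\begin{proof}
We treat both parts together, assuming in (b) that the maximum is \(o(R_k^{p'})\). Normalize as in \eqref{eq:cases} and Lemma~\ref{lem:nearest}. Let \(D_k=\R^n\) in (a). In (b), let \(D_k\) be the image of \(B_{R_k}\) under these normalizations, so that \(w_k<W\) on \(\overline{\HH_{t_k}}\cap\partial D_k\) for large \(k\). It suffices to prove that \(w_k=W\) on \(\HH_{t_k}\cap D_k\) for large \(k\).

\smallskip
\noindent\textbf{A one-sided bound.}
On a compact subset of \(\overline\Omega\setminus B_{r_0}\), for large \(k\) and small \(s\), the difference \(\varphi=W_s-w_k\) solves a linear problem
\begin{equation}\label{eq:difference}
\dv(A_k\nabla\varphi)=\beta_k\cdot\nabla\varphi+c_k\varphi,\qquad e_1\cdot A_k\nabla\varphi=0\ \text{ on }\partial\Omega,
\end{equation}
where \(A_k=\int_0^1A(\nabla w_k+\theta\nabla\varphi)\,d\theta\). Since \(\nabla W\ne0\), this problem is uniformly elliptic, and by (R1) its coefficients are bounded in \(C^\alpha\). Local boundedness and Harnack's inequality \cite[Theorems 8.17 and 8.20]{GT} hold up to \(\partial\Omega\) by even reflection. The \(C^{1,\alpha}\) estimates of \cite{Lieberman} also apply. All constants are independent of \(k\).

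In particular, \(|w_k-W|\le Cd_k\) for \(2r_0\le|x|\le3r_0\). Since \(Q>0\) there, we can fix \(C_0\) such that \(s_k:=C_0d_k\) satisfies \(w_k\le W_{s_k}\) on \(S_{2r_0}\). Lemmas~\ref{lem:growth} and~\ref{lem:comparison} give
\begin{equation}\label{eq:onesided}
\psi_k:=W_{s_k}-w_k\ge0\qquad\text{on }(\HH_{t_k}\cap D_k)\setminus\overline{B_{2r_0}} .
\end{equation}

\smallskip
\noindent\textbf{The distance \(d_k\) vanishes.}
Suppose that \(d_k>0\) along a subsequence. The functions \(\psi_k/d_k\) are nonnegative, solve \eqref{eq:difference}, and are bounded on \(S_{3r_0}\). By Harnack's inequality they are locally bounded on \(\overline\Omega\setminus\overline{B_{2r_0}}\). A subsequence therefore converges there in \(C^1_{\rm loc}\) to some \(\psi\ge0\).

We now linearize the Pohozaev field \eqref{eq:Pi}. For \(w=W\) we have
\[
V-be_1=x,\qquad \frac{|\nabla W|^p}p-\frac K{p'}-b\,\partial_1W=Q .
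\]
Thus \(\Pi_b[W]=0\), and by scaling \(\Pi_b[W_s]=0\) for all \(s\). The derivative of \(\Pi_b\) at \(W\) in the direction \(\psi\) is
\[
W^{-n}\bigl\{(x\cdot\nabla\psi-\psi)x+QA\nabla\psi-(x\cdot\nabla\psi)x\bigr\}=W^{-n}(QA\nabla\psi-\psi x)=Y .
\]
Hence \(-\Pi_b[w_k]/d_k\to Y\) locally uniformly. By Lemma~\ref{lem:pohozaev}, the field \(\Pi_b[w_k]\) is divergence free on all of \(\Omega_r\) and tangent to \(\partial\Omega\), so its flux through \(S_r\) is zero. The limit \(Y\) therefore satisfies the hypotheses of Lemma~\ref{lem:linear}.

Let \(X_k=V_k-x-be_1\). It is tangent to \(\partial\Omega\). Since \(V[W_s]=e^sx+be_1\),
\[
X_k/d_k\longrightarrow C_0x-A\nabla\psi\qquad\text{locally uniformly on }\overline\Omega\setminus\overline{B_{2r_0}} .
\]
Fix \(R\ge8r_0\). Apply \eqref{eq:obata} to \(X_k\), with \(\eta=1\) on \(B_R\), \(\eta=0\) outside \(B_{2R}\) and \(|\nabla\eta|\le1/R\). By \eqref{eq:far} and Lemma~\ref{lem:linear},
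\[
\limsup_{k\to\infty}\frac1{d_k^2}\int_{\Omega_{6r_0}}|E_k|^2
\le CR^{(1-n)p'-2}\int_{\Omega_{2R}\setminus\Omega_R}|C_0x-A\nabla\psi|^2
\le CR^{-\frac{n-p}{p-1}} .
\]
Letting \(R\to\infty\) contradicts \eqref{eq:nearest}. Thus \(d_k=0\) for all large \(k\).

\smallskip
\noindent\textbf{Continuation.}
Now \(s_k=0\) and \(w_k=W\) on \(\Omega_{4r_0}\). The open set in \eqref{eq:onesided} is connected, and \(\psi_k\) vanishes on part of it. At any zero of \(\psi_k\) in this set we have \(\nabla w_k=\nabla W\ne0\). So \(\psi_k\ge0\) solves a uniformly elliptic linear equation nearby, and it vanishes nearby by Harnack's inequality. The zero set is thus open and closed, and \(w_k=W\) on \(\HH_{t_k}\cap D_k\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Let \(\Theta\ne0\), let \(u\) be a positive solution of \eqref{eq:main}, and let \(w=u^{-1/a}\). Proposition~\ref{prop:reduction} shows that \(\Theta>0\), which proves (ii). It also provides rescalings of \(w\) that converge to a bubble. By Proposition~\ref{prop:rigidity}(a), one of these rescalings is a bubble. Hence \(w\) is a bubble, and \(u\in\mathcal M\).
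\end{proof}

The same argument shows that, when \(K\ne0\), every entire solution on \(\R^n\) is a bubble.

\subsection{Proof of Theorem~\ref{thm:harnack}}

\begin{proof}
By scaling we may take \(R=1\). If the estimate fails, there are solutions \(w_k\) on \(B_3^+\) and points \(x_k\in B_1^+\) such that
\[
w_k(x_k)\,m_k^{p-1}\to0,\qquad m_k:=\sup_{B_2^+}w_k .
\]
In particular \(w_k(x_k)\to0\). Apply Lemma~\ref{lem:select} with \(L_k=w_k(x_k)^{-1/2}\). Then \(|y_k-x_k|\to0\), and the rescalings \(\tilde w_k(x)=w_k(y_k+\ell_kx)/\ell_k\) converge to an entire solution on some \(\HH_t\). If \(K=0\), then \(h>0\), and \(t<\infty\) by Lemma~\ref{lem:flat}. By the previous subsection, the limit is therefore a bubble.

Let \(R_k=1/(2\ell_k)\). On the part of its domain in \(\overline{B_{R_k}}\) we have \(\tilde w_k\le m_k/\ell_k\), and
\[
\frac{m_k}{\ell_kR_k^{p'}}=2^{p'}\bigl(\ell_k\,m_k^{p-1}\bigr)^{\frac1{p-1}}\to0 .
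\]
This contradicts Proposition~\ref{prop:rigidity}(b).
\end{proof}

\appendix

\section{Comparison outside a ball}\label{sec:appendix}

Both lemmas below use the following observation. Suppose that a solution is touched from one side by a smooth function with nonzero gradient. At an interior contact point the solution is smooth, and the two \(p\)-Laplacians are ordered in the same way as the functions. At a boundary contact point the tangential gradients agree and the derivatives \(\partial_1\) are ordered. Since \(q_1\mapsto|q|^{p-2}q_1\) is increasing, the quantities \(|\nabla v|^{p-2}\partial_1v\) are also ordered in the same way as the functions.

\begin{lemma}\label{lem:growth}
Every entire solution satisfies \(w(x)\le C(1+|x|)^{p'}\), with \(C\) depending on \(w\).
\end{lemma}

\begin{proof}
We may assume that the domain is \(\HH\) or \(\R^n\). Let \(u=w^{-a}\). For \(|x-e_1|\ge1/2\) put
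\[
Z(x)=\left(\frac{p'\kappa}{|\kappa(x-e_1)|^{p'}-|K|-1}\right)^{a}.
\]
Take \(\kappa>|h|\) so large that \(Z\) is well defined and \(Z<u\) on \(|x-e_1|=1/2\). The function \(Z^{-1/a}\) solves \eqref{eq:w} with \((K,h)\) replaced by \((-|K|-1,-\kappa)\). Hence
\[
\Delta_pZ>|\lambda|Z^{p^*-1},\qquad |\nabla Z|^{p-2}\partial_1Z>|\sigma|Z^{p^\#-1}\ \text{ on }\{x_1=0\}.
\]
If \(Z-u\) is positive somewhere, it has a positive maximum, because \(Z\to0\) at infinity. At an interior maximum, \(\Delta_pZ\le\Delta_pu\le|\lambda|Z^{p^*-1}\). At a boundary maximum,
\[
|\nabla Z|^{p-2}\partial_1Z\le|\nabla u|^{p-2}\partial_1u\le|\sigma|Z^{p^\#-1}.
\]
Both are impossible, so \(u\ge Z\).
\end{proof}

As in Section~\ref{sec:proof}, let \(W_s(x)=e^{-s}(|e^sx+be_1|^{p'}+K)/p'\).

\begin{lemma}\label{lem:comparison}
The following holds for all sufficiently large \(r_0\), depending only on \(n,p,K,h\). Assume that \(t=0\) and \(b=h\), or that \(t\ge|h|\) and \(b=0\). Let \(s\ge0\), let \(D\subset\{|x|>r_0\}\) be open, and let \(w\) be a solution on \(\overline{\HH_t}\cap\overline D\) with \(w/|x|^{p'}\) bounded. If \(w\le W_s\) on \(\overline{\HH_t}\cap\partial D\), then \(w\le W_s\) on \(\overline{\HH_t}\cap D\).
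\end{lemma}

\begin{proof}
Write \(\mathcal F_K[v]=v\Delta_pv-\frac n{p'}(|\nabla v|^p+K)\). For \(\mu\ge0\), \(\eps>0\) and \(0<\theta<1/2\), define
\[
f(x)=\log(|x|-\theta x_1),\qquad v_\mu(x)=W_{\mu+\eps f(x)}(x).
\]
Note that \(f\ge0\) for \(|x|\ge2\). We claim that \(\theta\) and \(r_0\) can be fixed so that, for all small \(\eps\), all \(\mu\ge0\) and \(|x|\ge r_0\),
\begin{equation}\label{eq:strict}
\nabla v_\mu\ne0,\qquad\mathcal F_K[v_\mu]<0,\qquad V_1[v_\mu]<h\ \text{ on }\partial\HH_t .
\end{equation}

Fix \(x=\rho\omega\) with \(|\omega|=1\). Put
\[
\delta=e^{-\mu-\eps f(x)}/\rho\le1/r_0,\qquad b'=\delta b,\qquad K'=\delta^{p'}K,\qquad g(y)=f(y)-f(\omega).
\]
Then \(v_\mu(\rho y)=\rho\,\delta^{1-p'}\Psi(y)\), where
\[
\Psi(y)=\frac{e^{-\eps g(y)}}{p'}\Bigl(\bigl|e^{\eps g(y)}y+b'e_1\bigr|^{p'}+K'\Bigr).
\]
It follows that
\[
\mathcal F_K[v_\mu](x)=\delta^{-p'}F,\qquad V_1[v_\mu](x)=e^{\mu+\eps f(x)}x_1+b+\delta^{-1}N,
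\]
with \(F:=\mathcal F_{K'}[\Psi](\omega)\) and \(N:=V_1[\Psi](\omega)-\omega_1-b'\).

For small \((\eps,b',K')\) the vector \(\nabla\Psi(\omega)\) is close to \(\omega\). So \(F\) and \(N\) are smooth functions of \((\eps,b',K',\theta,\omega)\), and both vanish when \(\eps=0\). We compute their \(\eps\)-derivatives at \(\eps=b'=K'=0\). When \(b'=K'=0\) we have \(\Psi=|y|^{p'}e^{\eps g/(p-1)}/p'\). If also \(\theta=0\), then \(\Psi=|y|^\gamma/p'\) with \(\gamma=p'+\eps/(p-1)\), and
\[
F=\Bigl(\frac\gamma{p'}\Bigr)^p(n-p)\Bigl(\frac1\gamma-\frac1{p'}\Bigr).
\]
Thus \(\partial_\eps F<0\). Fix \(\theta>0\) so small that this inequality persists for all \(\omega\). Next, \(\nabla\Psi(\omega)=\omega+\frac\eps p\nabla f(\omega)\), so that
\[
\partial_\eps N=\frac1p\,e_1\cdot A(\omega)\nabla f(\omega)
=\frac{(p-1)\omega_1-\theta\bigl(1+(p-2)\omega_1^2\bigr)}{p(1-\theta\omega_1)}<0
\qquad\text{if }\omega_1\le0 .
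\]
By compactness, when \(\eps>0\) and \(\delta\) are small, \(F<0\) for all \(\omega\) and \(N<0\) for \(\omega_1\le0\). On \(\partial\HH_t\) we have \(\omega_1\le0\) and \(e^{\mu+\eps f}x_1+b\le b-t\le h\). This proves \eqref{eq:strict}.

Enlarge \(r_0\) so that \(\partial_sW_s>0\) and \(W_s\ge c\,e^{s/(p-1)}|x|^{p'}\) for all \(s\ge0\) and \(|x|\ge r_0\). Then \(v_\mu\) increases strictly with \(\mu\), and \(v_\mu\ge w\) for large \(\mu\). Moreover \(v_0/w\to\infty\) as \(|x|\to\infty\). Let \(\mu_*\) be the least \(\mu\ge s\) for which \(v_\mu\ge w\) on \(\overline{\HH_t}\cap\overline D\).

If \(\mu_*>s\), then \(v_{\mu_*}\) touches \(w\) at some point. This point is not on \(\partial D\), where \(v_{\mu_*}>W_s\ge w\). By the observation at the start of the appendix, at this point either \(\mathcal F_K[v_{\mu_*}]\ge0\), or the point lies on \(\partial\HH_t\) and \(V_1[v_{\mu_*}]\ge h\). Both contradict \eqref{eq:strict}. Hence \(w\le v_s\), and the lemma follows as \(\eps\to0\).
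\end{proof}

\end{document}
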